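\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\emptyset}{\varnothing}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\op}{^{\mathrm{op}}}

\begin{document}
\sloppy

\title{The state complexity of complementation and union for unambiguous finite automata is $2^{\Theta(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the state complexity of complementing
unambiguous finite automata (UFA) up to a constant factor in the exponent.
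It is proved that the complement of a language recognized by an $n$-state UFA
may require a UFA with $2^{\Omega(n)}$ states,
and that the same holds for the union of two such languages.
An upper bound of $2^{n/2+O(\log n)}$ was known,
whereas the known lower bounds were quasi-polynomial.
An alphabet of polynomial size is sufficient for the new bounds,
and over a two-symbol alphabet the complement still requires $2^{\Omega(n/\log n)}$ states.
Neither matrix rank nor two-party communication complexity can give such bounds.
The proof instead uses subgroups of the transition monoid
to split a UFA into terms that follow few variables at a time,
and then constructs a signed weight function that vanishes on all such terms.
\end{abstract}

\section{Introduction}

A nondeterministic finite automaton (NFA) is \emph{unambiguous} (UFA)
if no string has more than one accepting computation.
A basic question about this model is how many states it needs for a given task,
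and the hard part of this question is proving lower bounds.
The standard tool is a theorem of Schmidt~\cite{Schmidt},
which bounds the size of a UFA from below by the rank of the communication matrix of its language.
With its help, Leung~\cite{Leung} showed that making an $n$-state NFA unambiguous takes $2^n-1$ states.
The rank was also determined for the simulation of two-way automata by UFA:
by S.~Petrov, F.~Petrov and Okhotin~\cite{PetrovPetrovOkhotin} in the deterministic case,
and by S.~Petrov and Okhotin~\cite{PetrovOkhotin} in the nondeterministic case.
The latter paper proves that its bound is the best one that Schmidt's theorem can provide,
and points out the need for other methods.

The best-known problem that calls for such methods
is the \emph{complementation} of UFA.
Okhotin~\cite{Okhotin} proved that it may take $n^{2-o(1)}$ states,
and Colcombet~\cite{Colcombet} conjectured that polynomially many states always suffice.
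This was refuted by Raskin~\cite{Raskin},
with a lower bound of $n^{(\log\log\log n)^{\Omega(1)}}$ for a unary alphabet;
in the unary case, Czerwi\'nski et al.~\cite{Czerwinski} gave an upper bound of $n^{\log n+O(1)}$.
For a two-symbol alphabet, G\"o\"os, Kiefer and Yuan~\cite{GoosKieferYuan}
raised the lower bound to $n^{\widetilde\Omega(\log n)}$,
where $\widetilde\Omega$ hides powers of $\log\log n$,
and established the same bound for the \emph{union} of two UFA.
Their bound for complementation, like Raskin's, applies even if the complement is recognized by an NFA.
It relies on a result in communication complexity by Balodis et al.~\cite{Balodis},
which was recently made optimal by Pabbaraju~\cite{Pabbaraju}.
The known upper bounds are exponential:
Jir\'asek Jr.\ et al.~\cite{Jirasek} represented the complement by a UFA with $O(2^{0.79n})$ states,
and Indzhev and Kiefer~\cite{IndzhevKiefer} reduced this to $\sqrt{n+1}\cdot 2^{n/2}$.
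Closing the gap is posed as an open problem by G\"o\"os, Kiefer and Yuan,
and Indzhev and Kiefer leave open the possibility of a subexponential construction.

The existing methods cannot close this gap from below.
If a language has an $n$-state UFA,
then the communication matrix of its complement has rank at most $n+1$.
Moreover, by a theorem of Yannakakis~\cite{Yannakakis},
this matrix has a deterministic protocol with $O(\log^2 n)$ bits.
Therefore, an argument that cuts the input into a prefix and a suffix,
and then counts rectangles in the matrix,
cannot prove more than $n^{O(\log n)}$.

This paper shows that the upper bounds are of the right order.
\emph{Both the complement of an $n$-state UFA and the union of two $n$-state UFA
require $2^{\Theta(n)}$ states in the worst case}
(Theorems~\ref{thm:complement}--\ref{thm:tight}).
This holds for alphabets of polynomial size,
and for a fixed alphabet the lower bound is $2^{\Omega(n/\log n)}$ (Theorem~\ref{thm:small}).
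As a consequence, the bound in Schmidt's theorem can be exponentially smaller than the truth,
which is the largest gap possible.

The proof uses strings in which Boolean variables are spread over long intervals.
The value of a variable is determined by a product of permutations written along its interval,
so that a computation has to follow the variable throughout the interval in order to learn it.
It is shown that every $s$-state UFA splits into non-negative terms,
each following only $O(\log s)$ variables at any one time.
On the other hand, a recursive construction of depth $O(d)$
gives a function whose negation needs terms that follow $d$ variables at once.
Each level of the recursion costs only a constant number of states in the witness UFA.

Several ingredients have earlier sources.
Unambiguity is ensured by a graph on the states, as in the work of Indzhev and Kiefer~\cite{IndzhevKiefer};
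the relations that respect such graphs are Girard's linear maps between coherence spaces~\cite{Girard}.
Sums of non-negative terms with few variables are the \emph{conical juntas} of G\"o\"os et al.~\cite{GLMWZ}.
They were applied to UFA by G\"o\"os, Kiefer and Yuan~\cite{GoosKieferYuan},
whose tensor product argument is reused here for the union;
the difference is that the total number of variables in a term is now unrestricted.
Deducing dependence on few variables from a subgroup of small index
comes from lower bounds for symmetric linear programs~\cite{Yannakakis,CLRS}.
Permutation actions of subgroups of unambiguous monoids are classical~\cite[Ch.~9]{BPR}.
Lifting permutations to subgroups of a transition monoid,
combined with a recursion that adds a constant number of states per level,
also underlies the recent exponential lower bound
for complementing two-way automata by OpenAI~\cite{OpenAI}.
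The lower bound proofs below are self-contained.

\section{Definitions}

The set $\{1,\ldots,k\}$ is denoted by $[k]$.
Relations and permutations are composed from left to right.
Graphs are finite, undirected and without loops, so adjacent vertices are always distinct.
An \emph{embedding} of one graph into another is an isomorphism onto an induced subgraph.

\begin{definition}
An NFA over a finite alphabet $\Sigma$ has a finite set of states $Q$,
sets of initial and of accepting states,
and a relation $\delta_a \subseteq Q\times Q$ for each symbol $a\in\Sigma$.
A \emph{computation} on $a_1\ldots a_\ell$ is a sequence of states $q_0,\ldots,q_\ell$,
with $q_0$ initial and $(q_{i-1},q_i)\in\delta_{a_i}$ for all $i$.
It is \emph{accepting} if $q_\ell$ is an accepting state.
The automaton $\mathcal A$ recognizes the set $L(\mathcal A)$ of strings that have an accepting computation.
It is a UFA if each string has at most one.
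\end{definition}

The \emph{communication matrix} of a language $L$ is indexed by strings;
its entry $(u,v)$ is $1$ if $uv\in L$, and $0$ otherwise.

The proofs use the group $A_5$ of even permutations of $[5]$.
It has order $60$, and all its proper subgroups have index at least $5$.
Since it is simple and non-abelian,
every normal subgroup of a finite direct power $A_5^X$ is a product of some of the direct factors.

\section{Lower bound for complementation}

\subsection{The witness language and its UFA}

The states of the witness automaton are the vertices of a graph.
The automaton is unambiguous because two computations that have once diverged
stay in adjacent vertices from then on.

\begin{definition}
Let $G$ and $G'$ be graphs.
Two pairs $(u,u'),(v,v')\in V(G)\times V(G')$ are \emph{compatible}
if they are the same pair,
or $u$ and $v$ are distinct and non-adjacent,
or $u'$ and $v'$ are adjacent.
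A relation from $G$ to $G'$ is \emph{coherent} if every two of its pairs are compatible.
\end{definition}

\begin{lemma}\label{lem:unambiguous}
Let the states of an NFA be the vertices of a graph,
let every symbol act by a coherent relation,
and let there be one initial and one accepting state.
Then the NFA is unambiguous.
\end{lemma}
\begin{proof}
Consider two different computations on the same string.
At the first step where they differ, they go from the same vertex to different vertices,
which must be adjacent.
At each later step they go from adjacent vertices to adjacent vertices.
Hence they end in different states.
\end{proof}

The graph is defined next; the reasons for its form will become clear in Section~\ref{sec:embedding}.
Let $c=66$.
A \emph{type} consists of a \emph{number} in $[c]$,
a \emph{list}, which is a subset of $[c]$,
a \emph{colour} $\sigma\in\{1,2\}$,
and three bits $\alpha_1,\alpha_2,\beta$.
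For $h\geq 1$, let $N=12(h+1)$.
A pair of integers $(p,r)$ with $0\leq p<r\leq N$ is \emph{admissible}
if there is a power of two $g\geq 1$ that divides both $p$ and $r$ and satisfies $r-p\leq 3g$.

\begin{definition}\label{def:U}
The vertices of the graph $U_h$ are the triples $(p,r,\tau)$,
where $(p,r)$ is admissible and $\tau$ is a type;
$p$ is called the \emph{position} and $r$ the \emph{reach}.
Let $u=(p,r,\tau)$ and $v=(p',r',\tau')$, with $p\leq p'$.
These vertices are adjacent in the following cases:
\begin{itemize}
\item $p=p'$, their numbers are distinct, and each number is in the list of the other vertex;
\item $p<p'\leq r$ and $\alpha_{\sigma(v)}(u)=1$;
\item $p'>r$ and $\beta(u)=1$.
\end{itemize}
The automaton $\mathcal A_h$ has the vertices of $U_h$ as its states.
One arbitrarily chosen vertex $q_0$ is its only initial state and its only accepting state.
The alphabet consists of all coherent relations from $U_h$ to itself,
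and each symbol acts as this relation.
\end{definition}

For each $g$, at most $3N/g$ pairs satisfy the above condition,
so there are at most $6N$ admissible pairs.
The number of types is a constant.
By Lemma~\ref{lem:unambiguous}, $\mathcal A_h$ is a UFA with $O(h)$ states.

\subsection{Gates}

The strings that are hard for the complement are first described without reference to $U_h$.
They contain variables that extend over many positions.

\begin{definition}
A \emph{schedule} is a sequence $X_0,\ldots,X_m$ of finite sets of variables;
those in $X_t$ are \emph{active} at the moment $t$.
Denote $X=\bigcup_t X_t$ and $\Gamma_t=A_5^{X_t}$.
A \emph{setting} is a sequence $\gamma_0,\ldots,\gamma_m$ with $\gamma_t\in\Gamma_t$.
It defines the following \emph{assignment} $\xi\in\{0,1\}^X$.
For $x\in X$, multiply the $x$-components of all $\gamma_t$ with $x\in X_t$, in the order of increasing $t$.
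Then $\xi_x=1$ if the product fixes the point $1$, and $\xi_x=0$ otherwise.
\end{definition}

The basic object is a segment that two computations may enter together,
but at most one of them can traverse.

\begin{definition}
A \emph{gate} consists of the following.
\begin{itemize}
\item Graphs $G_0,\ldots,G_m$, called \emph{layers}, in which every vertex belongs to \emph{side} 1 or side 2.
Each of $G_0$ and $G_m$ has exactly one vertex of each side;
these are adjacent in $G_0$ and non-adjacent in $G_m$.
\item For each $t\in[m]$, a coherent relation $\rho_t$ from $G_{t-1}$ to $G_t$ that preserves sides.
\item A schedule $X_0,\ldots,X_m$, and, for each $t$,
an action of $\Gamma_t$ on $G_t$ by automorphisms that preserve sides.
\end{itemize}
Side $j$ is \emph{open} under a setting if the relation $\gamma_0\rho_1\gamma_1\cdots\rho_m\gamma_m$
connects the vertex of side $j$ in $G_0$ to the one in $G_m$.
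It is required that this depends only on the assignment.
Let $f_j(\xi)=1$ if side $j$ is open, and $f_j(\xi)=0$ otherwise.
\end{definition}

The \emph{trivial gate} $K_0$ has $m=1$, $\rho_1=\emptyset$ and no variables.
For a gate $K$, the gate $K\op$ is obtained by exchanging the two sides.
Larger gates are assembled from smaller ones according to plans.

\begin{definition}
A \emph{plan} has finitely many \emph{threads}, each belonging to side 1 or 2, and finitely many variables.
A thread may \emph{require} a variable to have a certain value, and then it is a \emph{reader} of this variable.
The plan is a sequence of instructions of three kinds:
\emph{start} $x$, \emph{finish} $x$, and \emph{call} $K(P,Q)$,
where $K$ is a gate and $P,Q$ are distinct threads.
Each variable is started once and later finished once, and is \emph{running} in between.
The two threads in a call may not be readers of any running variable.

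Two threads \emph{meet} at a call on these two threads,
and at the finish of a variable of which they require different values.
Every two threads must meet exactly once.
\end{definition}

Every call has its own copy of the variables of the called gate.
In a call $K(P,Q)$, the thread $P$ \emph{uses} side 1 of $K$ and $Q$ uses side 2.
Under an assignment to the variables of the plan and of all its calls,
a thread \emph{passes} if all its requirements hold and every side that it uses is open.

A plan is turned into a gate as follows.
There is an \emph{own layer} at the beginning of the plan and after each instruction.
Its vertices are the threads, each equipped in all possible ways
with one point of $[5]$ for every running variable that it reads.
A vertex has the side of its thread.
Two vertices are adjacent if their threads are distinct, have not met yet,
and carry the same point for every running variable that both of them read.
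The running variables are active, and their components act on the corresponding points.
The layers are connected in the following way.
\begin{itemize}
\item The vertex of side $j$ in $G_0$ is related to all threads of side $j$ at the beginning,
and all threads of side $j$ at the end are related to the vertex of side $j$ in $G_m$.
The layers $G_0$ and $G_m$ are also counted as own layers.
\item Starting $x$ equips every reader of $x$ with the point $1$.
\item Finishing $x$ discards the vertices that require $x=1$ and carry a point other than $1$,
and those that require $x=0$ and carry the point $1$.
In the remaining vertices, the point for $x$ is erased.
\item A call $K(P,Q)$ contributes one layer for each layer of $K$.
It consists of that layer of $K$ and of the \emph{waiting vertices},
which are the vertices of all other threads, with the same edges between them as before the call.
A vertex of side 1 in $K$ takes the side of $P$,
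and is adjacent to the waiting vertices of those threads that have not met $P$.
The vertices of side 2 in $K$ similarly stand for $Q$.
The relations of $K$ are extended by the identity on the waiting vertices.
Both the running variables and the active variables of $K$ are active, and act as before.
The first and the last of these layers are naturally isomorphic
to the own layers before and after the call, and are connected to them by these isomorphisms.
\end{itemize}

\begin{lemma}\label{lem:plan}
This construction defines a gate.
Its side $j$ is open if and only if some thread of side $j$ passes.
\end{lemma}
\begin{proof}
All relations preserve sides, and all group elements act by side-preserving automorphisms.
The first relation is coherent because it leads to a complete graph.
The last one is coherent because it is a function on a graph without edges, all threads having met.
Starting a variable is a function that preserves adjacency.
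Finishing $x$ is a partial function.
If it keeps two adjacent vertices that both read $x$,
then they carry the same point and hence require the same value,
so their threads do not meet here.
Thus it preserves adjacency as well.
Within a call, two pairs from $K$ are compatible because $K$ is a gate.
A pair from $K$ is compatible with an identity pair on a waiting vertex,
because their adjacency depends only on the side in $K$, and this side is preserved.

Every path through the layers follows one thread.
When $x$ is finished, the point that the path carries for $x$
is the image of $1$ under the product that defines the value of $x$.
Hence a thread has a path through all layers exactly when it passes.
\end{proof}

\subsection{Hard gates}

A \emph{cube} is the set of all assignments that give prescribed values
to the variables in some set $Y\subseteq X$; the cube is said to \emph{fix} these variables.
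Its \emph{width} is $\max_t|Y\cap X_t|$,
the greatest number of fixed variables that are active at the same time.
A cube \emph{blocks} side $j$ of a gate if $f_j=0$ on the whole cube.
For a function $\nu$ on assignments, denote $\nu(C)=\sum_{\xi\in C}\nu(\xi)$.

\begin{definition}\label{def:hard}
A gate is \emph{$(a_1,a_2)$-hard} if it has a \emph{weight function} $\nu\colon\{0,1\}^X\to\mathbb Z$ such that
\begin{enumerate}
\item $\nu(\xi)\neq 0$ implies $f_1(\xi)=f_2(\xi)=0$;
\item the sum of all values of $\nu$ is $1$;
\item for $j=1,2$, every cube $C$ that blocks side $j$ and has $\nu(C)\neq 0$ is of width at least $a_j$.
\end{enumerate}
\end{definition}

The trivial gate is $(0,0)$-hard. Hardness is increased by two plans.
In both of them, threads named $P$ belong to side 1 and threads named $Q$ belong to side 2.

\medskip\noindent
\textbf{The gate $S(K)$.}
The threads are $P_0,\ldots,P_3,Q_0,\ldots,Q_3$, and the variables are $x_1,x_2,x_3,z$.
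For $i\in[3]$, the threads $P_i$ and $Q_i$ require $x_i=1$.
Both $P_0$ and $Q_0$ require $x_1=x_2=x_3=0$;
in addition, $P_0$ requires $z=0$ and $Q_0$ requires $z=1$.
The instructions are:
\begin{enumerate}
\item Start $z$.
\item For $i=1,2,3$: start $x_i$;
call $K$, in any order, on every pair of threads
from $\{P_j,Q_j\mid j\in[3],\ j\neq i\}$ that have not met yet;
finish $x_i$.
\item Finish $z$.
\end{enumerate}
Every two threads with non-zero indices miss some index in $[3]$, and therefore meet at a call.
All other pairs meet at a variable.

\medskip\noindent
\textbf{The gate $T(K,K')$.}
The threads are $P,P_0,Q_1,Q_2$, and the variables are $x_1,x_2$.
The thread $Q_i$ requires $x_i=1$, the thread $P_0$ requires $x_1=x_2=0$, and $P$ requires nothing.
The instructions are:
\begin{enumerate}
\item Start $x_2$; call $K(P,Q_1)$; finish $x_2$.
\item Call $K'(P,P_0)$; call $K'(Q_1,Q_2)$.
\item Start $x_1$; call $K(P,Q_2)$; finish $x_1$.
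\end{enumerate}
Each of these three rounds takes care of two of the six pairs of threads.

\medskip
Iterating the first plan alone would already give hard gates.
The second plan is needed to keep the number of states linear:
during its calls of $K$, the waiting threads do not distinguish between the two sides of $K$.

\begin{lemma}\label{lem:hard}
\textup{(i)} If $K$ is $(a,a)$-hard, then $S(K)$ is $(a+1,a+1)$-hard.

\textup{(ii)} If $K$ is $(a,b)$-hard, with $b\leq a+1$, and $K'$ is $(a+1,a+1)$-hard,
then $T(K,K')$ is $(a+1,b)$-hard.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_k$ be the $x$-variables of the plan, so that $k=3$ in (i) and $k=2$ in (ii).
Define a function $\nu_0$ on assignments to the variables of the plan.
If some $x_i$ equals $1$, and, in case (i), $z=0$, let
\[
	\nu_0=(-1)^{1+x_1+\ldots+x_k};
\]
otherwise, let $\nu_0=0$.
The sum of all values of $\nu_0$ is $1$.
Let $\nu$ be the product of $\nu_0$ and of the weight functions of all calls.
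Then the sum of all values of $\nu$ is $1$ as well.
If $\nu(\xi)\neq 0$, then the threads with index $0$ do not pass, since some $x_i$ is $1$.
Every other thread takes part in a call, in which neither side is open.
This proves the first two conditions of Definition~\ref{def:hard}.

Let $C$ be a cube that blocks side $j$ and has $\nu(C)\neq 0$.
It is a product of a cube $C_0$ on the variables of the plan and of one cube for each call.
Its weight is the product of the weights of these factors, so all of them are non-zero.
Four observations follow.
\begin{itemize}
\item[(a)] There is an $i$ for which $C$ does not fix $x_i=0$. Otherwise $\nu_0(C_0)=0$.
\item[(b)] If $C$ fixes some $x_i=1$, then it fixes all of $x_1,\ldots,x_k$.
Otherwise, flipping an unfixed one among them maps $C_0$ to itself and changes the sign of $\nu_0$,
so that $\nu_0(C_0)=0$.
\item[(c)] Every thread of side $j$ is \emph{stopped} in one of two ways:
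\emph{by a variable} of the plan that $C$ fixes against its requirement,
or \emph{at a call} whose factor of $C$ blocks the side used by the thread.
Indeed, otherwise the factors could be independently specialized so that the thread passes.
\item[(d)] Let a thread be stopped at a call of an $(a_1,a_2)$-hard gate, in which it uses side $i$.
Then the factor for this call has width at least $a_i$.
Hence $C$ has width at least $a_i$,
and at least $a_i+1$ if it also fixes a variable that is running during this call.
\end{itemize}

(i) Let $j=1$; the argument for $j=2$ is the same.
By (a), some thread $P_i$ with $i\geq 1$ is not stopped by a variable, so it is stopped at a call.
During this call, $z$ and one of the $x$-variables are running.
The thread $P_0$ takes part in no calls, and is therefore stopped by a variable.
Thus either $z$ is fixed, or, by (b), all $x$-variables are fixed.
In both cases, the width of $C$ is at least $a+1$ by (d).

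(ii) Let $j=1$.
If $P$ or $P_0$ is stopped at the call of $K'$, then the width is at least $a+1$.
Otherwise, $P$ is stopped at a call of $K$, in which it uses side 1 while an $x$-variable is running,
and $P_0$ is stopped by a variable.
By (b), both $x$-variables are fixed, and by (d), the width is at least $a+1$.

Let $j=2$. By (a), some $Q_i$ is stopped at a call,
either on side 2 of $K$ or in $K'$.
So the width is at least $\min(b,a+1)=b$.
\end{proof}

The gates used in the lower bound are now defined by
\[
	K_{d+1}=T\Big(T\big(K_d,S(K_d)\big)\op,\ S(K_d)\Big).
\]

\begin{corollary}\label{cor:hard}
The gate $K_d$ is $(d,d)$-hard.
\end{corollary}
\begin{proof}
If $K_d$ is $(d,d)$-hard, then $S(K_d)$ is $(d+1,d+1)$-hard.
Then $T(K_d,S(K_d))$ is $(d+1,d)$-hard, and it becomes $(d,d+1)$-hard after exchanging the sides.
Applying Lemma~\ref{lem:hard}(ii) again shows that $K_{d+1}$ is $(d+1,d+1)$-hard.
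\end{proof}

\subsection{Embedding the gates into the witness automaton}\label{sec:embedding}

The gate $K_d$ has exponentially many layers,
and the automaton cannot afford separate states for each of them.
However, it never needs to know the current layer:
it is enough that every layer, taken by itself, embeds into $U_h$.
In other words, $U_h$ has to be an induced-universal graph~\cite{KNR} for the layers.
The layers turn out to have the following structure.

\begin{definition}
A \emph{stack graph} has its vertices partitioned into \emph{cells} $W_1,W_2,\ldots$,
listed from top to bottom, each with at most $c$ vertices.
Some cells are \emph{marked}.
Every vertex has a colour $\sigma\in\{1,2\}$ and bits $\alpha_1,\alpha_2,\beta$.
For $u\in W_i$ and $v\in W_j$ with $i<j$, the following is required.
If $W_i$ is marked and no cell strictly between $W_i$ and $W_j$ is marked,
then $u$ and $v$ are adjacent if and only if $\alpha_{\sigma(v)}(u)=1$.
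In all other cases, they are adjacent if and only if $\beta(u)=1$.
\end{definition}

\begin{lemma}\label{lem:stack}
Every layer of $K_d$ is a stack graph with at most $2d+1$ cells.
\end{lemma}
\begin{proof}
The lemma is proved together with the following property.
\begin{itemize}
\item[$(*)$] In all cells down to the first marked one, inclusive, the colour of each vertex is its side.
All vertices below this cell have one and the same side.
\end{itemize}
If no cell is marked, this means that all colours are equal to the sides.

The layers of $K_0$ are single cells.
Exchanging the sides of a gate preserves the statement:
one can exchange the colours down to the first marked cell, because adjacency does not depend on them.
So it remains to assume the statement for two gates $K$ and $\widetilde K$, with at most $h$ cells,
and to prove it for $T(K,S(\widetilde K))$, with at most $h+1$ cells.
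Every vertex of a new cell is given its side as its colour.

An own layer of $T$ has at most $12$ vertices, and forms a single cell.

Consider a layer in a call of $K$.
In the first call, neither waiting thread has met $P$ or $Q_1$.
In the second call, each waiting thread has met both $P$ and $Q_2$.
Thus every waiting vertex is adjacent either to all vertices of the layer of $K$ or to none of them,
and this defines its bit $\beta$.
The waiting vertices form a new unmarked cell on top.
The vertices of $K$ keep their sides, so $(*)$ is preserved.

In a call of $S(\widetilde K)$, there are two waiting vertices of $T$.
An own layer of $S$ has at most $2\cdot 25+2\cdot 5+4=64$ vertices,
and together with these two it forms a single cell.
Any other layer consists of the waiting vertices of both plans, at most $c$ in total,
and of a layer $G$ of $\widetilde K$.
Let these waiting vertices form a new marked cell on top of $G$.
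The adjacency between such a vertex $u$ and a vertex of $G$
depends only on $u$ and on the side of the latter in $\widetilde K$.
Let $\alpha_1(u)$ and $\alpha_2(u)$ record it for the two sides.
Let $\beta(u)=\alpha_j(u)$, where $j$ is the common side in $\widetilde K$
of all vertices below the first marked cell of $G$, if there are any.
By $(*)$ for $G$, this is a stack graph.
Finally, both threads in a call of $S(\widetilde K)$ belong to the same side.
All vertices of $G$ take this side, and so $(*)$ holds again.
\end{proof}

A marked cell has to know where the next marked cell is, and this is the purpose of the reach.
Allowing all pairs $(p,r)$ would make the graph quadratic.
The next lemma shows that the admissible pairs are sufficient, if some gaps are left between the cells.

\begin{lemma}\label{lem:embedding}
Every stack graph with at most $h$ cells embeds into $U_h$.
\end{lemma}
\begin{proof}
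Let $i_1<\ldots<i_k$ be the indices of the marked cells, and let $i_0=0$ and $i_{k+1}=h+1$.
For $0\leq j\leq k$, let $u_j$ be the least power of two with $u_j\geq i_{j+1}-i_j$, and let
\[
	s_j=\max_{0\leq j'\leq k}\ u_{j'}\cdot 2^{-|j-j'|}.
\]
Then $s_j$ is a power of two, $s_j\geq i_{j+1}-i_j$,
and any two consecutive numbers $s_j$ differ by a factor of at most $2$.
Furthermore, $\sum_j s_j\leq 3\sum_j u_j\leq 6(h+1)$.

Let $p_0=0$, and let $p_{j+1}$ be the least multiple of $s_j$ that is at least $p_j+s_j$.
Then $s_j\leq p_{j+1}-p_j<2s_j$, and hence $p_{k+1}\leq N$.
For $j\geq 1$, the number $g=\min(s_{j-1},s_j)$ divides both $p_j$ and $p_{j+1}$,
and their difference is less than $4g$.
So the pair $(p_j,p_{j+1})$ is admissible.

A cell $W_i$ with $i_j\leq i<i_{j+1}$ is put at the position $p_j+i-i_j$, which is less than $p_{j+1}$.
The marked cell $W_{i_j}$ gets the reach $p_{j+1}$.
An unmarked cell at a position $p$ gets the reach $p+1$,
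and for its vertices one may assume $\alpha_1=\alpha_2=\beta$.
The vertices of each cell are numbered,
and the type of a vertex consists of its number, the numbers of its neighbours in the cell,
its colour and its bits.
Positions increase from top to bottom,
and the reach of a marked cell covers exactly the cells down to the next marked one.
Therefore, Definition~\ref{def:U} gives the correct adjacency for all pairs of vertices.
\end{proof}

The embedded gate defines a family of strings.
In these strings, each group element may be written as an arbitrarily long product.

\begin{definition}\label{def:express}
Fix a schedule $X_0,\ldots,X_m$ and a function $F\colon\{0,1\}^X\to\{0,1\}$.
A language $L$ \emph{expresses} $F$ if there are strings $v_0,\ldots,v_{m+1}$,
and strings $u_{t,\gamma}$ for all $t$ and $\gamma\in\Gamma_t$, with the following property.
Say that $u_{t,\eta_1}\cdots u_{t,\eta_k}$, with $k\geq 1$,
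\emph{represents} the element $\eta_1\cdots\eta_k\in\Gamma_t$.
Then, for every setting $\gamma_0,\ldots,\gamma_m$, with the assignment $\xi$,
and for all strings $z_t$ representing $\gamma_t$,
\[
	v_0z_0v_1z_1\cdots v_mz_mv_{m+1}\in L
	\quad\text{if and only if}\quad F(\xi)=1.
\]
\end{definition}

\begin{lemma}\label{lem:express}
The language $L(\mathcal A_{2d+1})$ expresses the function $f_1$ of the gate $K_d$.
Moreover, none of the strings $v_0z_0\cdots z_mv_{m+1}$ leads from $q_0$ to any state other than $q_0$.
\end{lemma}
\begin{proof}
Embed every layer into $U_{2d+1}$ by Lemmata~\ref{lem:stack} and~\ref{lem:embedding}.
Since the images are induced subgraphs,
each $\rho_t$ becomes a coherent relation on $U_{2d+1}$, that is, a symbol; let it be $v_t$.
Likewise, the action of $\gamma\in\Gamma_t$ on the embedded layer $G_t$ is a symbol $u_{t,\gamma}$.
Let $v_0$ consist of a single pair, from $q_0$ to the vertex of side 1 in $G_0$,
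and let $v_{m+1}$ consist of a single pair, from the vertex of side 1 in $G_m$ to $q_0$.
The accepting computations are exactly the paths through side 1 of the gate.
\end{proof}

\subsection{Decomposing a UFA into cubes}

It will now be shown that a small UFA can follow only a few variables at a time.
The reason is that a subgroup of small index cannot avoid many direct factors.

\begin{lemma}\label{lem:index}
A subgroup $H$ of index at most $s$ in $A_5^k$
contains all but at most $2\log_5 s$ of the $k$ direct factors.
\end{lemma}
\begin{proof}
Let $H_i\subseteq A_5$ be the group of $i$-th components
of those elements of $H$ whose first $i-1$ components are trivial.
Then $|H|=\prod_i|H_i|$.
Let $I=\{i\mid H_i\neq A_5\}$ and $J=[k]\setminus I$.
Each $i\in I$ contributes a factor of at least $5$ to the index, so $|I|\leq\log_5 s$.

The projection of $H$ to $A_5^J$ is surjective,
since the components in $J$ can be adjusted one by one, in increasing order.
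Let $H'$ consist of the elements of $H$ that are trivial on $I$.
It is normal in $H$, and by the surjectivity it is normal in $A_5^J$.
Hence it is a product of direct factors.
Since $|H'|\geq|H|/60^{|I|}\geq 60^{|J|-|I|}$, it misses at most $|I|$ of the factors in $J$.
Altogether, at most $2|I|$ factors are not contained in $H$.
\end{proof}

\begin{lemma}\label{lem:cubes}
Let a language recognized by a UFA with $s\geq 1$ states express a function $F$.
Then $F$ is a linear combination, with positive coefficients,
of characteristic functions of cubes of width at most $2\log_5 s$.
\end{lemma}
\begin{proof}
Remove all states that occur in no accepting computation.
For a string $w$, let $M(w)$ be the matrix that counts the paths labelled with $w$ between any two states.
Then $M(ww')=M(w)M(w')$, and by unambiguity all entries are $0$ or $1$.
If $\iota$ and $\omega$ are the characteristic vectors of the initial and of the accepting states,
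then $\iota M(w)\omega$ is $1$ if $w$ is accepted, and $0$ otherwise.

\emph{A group for each moment.}
Fix $t$.
The pairs $(\gamma,M(z))$, where $z$ represents $\gamma\in\Gamma_t$,
form a finite semigroup that projects onto $\Gamma_t$.
Let $E_t$ be a minimal subsemigroup that still projects onto $\Gamma_t$.
For $g\in E_t$, both $gE_t$ and $E_tg$ are subsemigroups with the same property,
and so they are equal to $E_t$.
Hence $E_t$ is a group.
Denote the matrix of $g\in E_t$ by $M_g$, and the matrix of the identity element by $e$.
Then $M_g=eM_g=M_ge$.

Consider the cone of all non-negative combinations of the rows of $e$.
It lies in the non-negative orthant and has at most $s$ generators.
Thus it is generated by its extreme rays, and there are at most $s$ of them.
Choose a non-zero row vector $r_{t,j}$ on each extreme ray. Then
\begin{equation}\label{eq:rays}
	e=\sum_j b_{t,j}\,r_{t,j}
\end{equation}
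for some non-negative column vectors $b_{t,j}$.
Right multiplication by $M_g=M_ge$ maps the cone into itself, and $e$ acts on it as the identity.
So the group $E_t$ acts on the cone by linear bijections, and permutes its extreme rays.
An element that preserves the ray of $r_{t,j}$ fixes this vector, because it has finite order.
Therefore, the stabilizer of $r_{t,j}$ has index at most $s$ in $E_t$,
and its projection $H_{t,j}$ has index at most $s$ in $\Gamma_t$.
Let $Y_{t,j}\subseteq X_t$ be the set of variables whose direct factors are not contained in $H_{t,j}$.
By Lemma~\ref{lem:index}, $|Y_{t,j}|\leq 2\log_5 s$.

\emph{Splitting into terms.}
Take any $g_0\in E_0,\ldots,g_m\in E_m$.
Their projections form a setting; let $\xi$ be its assignment.
By Definition~\ref{def:express},
\[
	F(\xi)=\iota\,M(v_0)M_{g_0}M(v_1)\cdots M_{g_m}M(v_{m+1})\,\omega.
\]
Substitute $M_{g_t}=\sum_j b_{t,j}r_{t,j}M_{g_t}$, which follows from~\eqref{eq:rays}, for each $t$.
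The right-hand side becomes a sum, over all sequences $(j_0,\ldots,j_m)$, of the terms
\begin{equation}\label{eq:term}
	\big(\iota M(v_0)b_{0,j_0}\big)\prod_{t=0}^m\phi_t(g_t),
	\qquad\text{where}\quad
	\phi_t(g)=r_{t,j_t}M_gM(v_{t+1})\,b_{t+1,j_{t+1}},
\end{equation}
and $b_{m+1,j_{m+1}}$ stands for $\omega$.
All factors are non-negative numbers.

\emph{Averaging.}
For a given $\xi$, choose a setting uniformly at random among those with the assignment $\xi$.
Then choose each $g_t$ independently and uniformly among the elements of $E_t$ that project to $\gamma_t$.
The value $F(\xi)$ is the sum of the expectations of the terms~\eqref{eq:term}.

Fix one term, and let $\psi_t(\gamma)$ be the average of $\phi_t(g)$ over all $g$ that project to $\gamma$.
The function $\phi_t$ is invariant under left multiplication by the stabilizer of $r_{t,j_t}$,
and so $\psi_t$ is invariant under left multiplication by $H_{t,j_t}$.
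Consequently, $\psi_t$ depends only on the components in $Y_{t,j_t}$.
Let $Y$ be the set of variables $x$ such that $x\in Y_{t,j_t}$ at \emph{every} moment $t$ when $x$ is active.
Then $|Y\cap X_t|\leq 2\log_5 s$ for all $t$.

If $x\notin Y$, then there is a moment $t$ at which $x$ is active,
but $\psi_t$ ignores the $x$-component of $\gamma_t$.
In the random setting, the components for different variables are independent.
The value $\xi_x$ restricts only the product of all $x$-components,
so those at the moments other than $t$ are uniform and independent, whichever this value is.
Hence the expectation of $\prod_t\psi_t(\gamma_t)$ does not depend on $\xi_x$.

Thus the expectation of the term is a non-negative function of the variables in $Y$.
Such a function is a non-negative combination of characteristic functions of cubes that fix exactly $Y$.
\end{proof}

\subsection{The resulting bound}

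\begin{theorem}\label{thm:complement}
For every $d\geq 1$, every UFA for the complement of $L(\mathcal A_{2d+1})$ has at least $5^{d/2}$ states.
Consequently, there is a constant $\epsilon>0$ such that, for all sufficiently large $n$,
some language recognized by an $n$-state UFA
has a complement that requires a UFA with at least $2^{\epsilon n}$ states.
\end{theorem}
\begin{proof}
Let $f$ be the function $f_1$ of the gate $K_d$,
and let $\nu$ be the weight function provided by Corollary~\ref{cor:hard}.
By Lemma~\ref{lem:express}, the complement expresses $1-f$.
Suppose that it has a UFA with $s<5^{d/2}$ states.
By Lemma~\ref{lem:cubes}, $1-f$ is a positive combination of cubes of width less than $d$.
Each of these cubes blocks side 1, and therefore has weight $0$.
Hence $\sum_\xi\nu(\xi)(1-f(\xi))=0$.
But by the first two conditions of Definition~\ref{def:hard}, this sum is $1$, which is a contradiction.

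The UFA $\mathcal A_{2d+1}$ has $O(d)$ states.
Given $n$, take the largest $d$ for which it has at most $n$ states, and add unreachable states.
\end{proof}

\section{Lower bound for union}

Let $L=L(\mathcal A_{2d+1})$, let $\Sigma$ be its alphabet, and let $\#$ be a new symbol.
Each of the languages $L\#\Sigma^*$ and $\Sigma^*\#L$ is recognized by a UFA
with one state more than $\mathcal A_{2d+1}$.
For their union, the weight function is turned into a kind of probability distribution,
under which $f$ has expectation greater than $1$.
This excess is amplified by placing many gates one after another, which does not increase the width.
The final step follows G\"o\"os, Kiefer and Yuan~\cite{GoosKieferYuan}.

\begin{theorem}\label{thm:union}
For every $d\geq 1$, every UFA for $L\#\Sigma^*\cup\Sigma^*\#L$ has at least $5^{d/2}$ states.
Consequently, the union of two $n$-state UFA requires $2^{\Omega(n)}$ states in the worst case.
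\end{theorem}
\begin{proof}
Let $f$ and $\nu$ be as in the proof of Theorem~\ref{thm:complement}.
The set of all assignments is a cube of width $0$ and of weight $1$, so it does not block side 1.
Hence $f$ takes the value $1$.
Let $\lambda=1+\sum_\xi|\nu(\xi)|$ and $B=\lambda\cdot|f^{-1}(1)|\geq 2$, and define
\[
	\mu(\xi)=\frac{\lambda f(\xi)-\nu(\xi)}{B-1}.
\]
Then $\sum_\xi\mu(\xi)=1$ and $\sum_\xi\mu(\xi)f(\xi)=\frac{B}{B-1}>1$.
Furthermore, $\mu(C)\geq 0$ for every cube $C$ of width less than $d$.
Indeed, if $C$ blocks side 1, then $\mu(C)=0$;
otherwise, $C$ contains an assignment with $f=1$, and $\lambda>\nu(C)$.

Choose $\ell$ so that $R=\big(\frac{B}{B-1}\big)^\ell>2$.
Concatenate $2\ell$ copies of the schedule of $K_d$, with disjoint sets of variables.
Let $F'$ be the product of the functions $f$ on the first $\ell$ copies,
and let $F''$ be their product on the last $\ell$ copies.
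Concatenate the corresponding strings from Lemma~\ref{lem:express}, with $\#$ in the middle.
By the second statement of that lemma,
the part before $\#$ is in $L$ exactly when $F'=1$, and the part after $\#$ is in $L$ exactly when $F''=1$.
So the union expresses the function $F=F'+F''-F'F''$.

Let $\widehat\mu$ be the product of $2\ell$ copies of $\mu$.
A cube of width less than $d$ is a product of $2\ell$ cubes of width less than $d$,
and hence its $\widehat\mu$-weight is non-negative.
If the union had a UFA with fewer than $5^{d/2}$ states,
then Lemma~\ref{lem:cubes} would give $\sum_\xi\widehat\mu(\xi)F(\xi)\geq 0$.
However, this sum equals $2R-R^2<0$.
\end{proof}

The union of two UFA is recognized by an NFA with at most two accepting computations on each string.
Thus, removing even this degree of ambiguity may cost $2^{\Omega(n)}$ states.

\section{Optimality of the lower bounds}

The matching upper bounds follow from a known result.

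\begin{oldtheorem}[Indzhev and Kiefer~\cite{IndzhevKiefer}]\label{thm:IK}
The complement of a language recognized by an $n$-state UFA, over any alphabet,
is recognized by a UFA with at most $\sqrt{n+1}\cdot 2^{n/2}$ states.
\end{oldtheorem}

\begin{theorem}\label{thm:tight}
The number of states in a UFA that is sufficient, and in the worst case necessary,
to recognize the complement of an $n$-state UFA is $2^{\Theta(n)}$.
The same is true for the union of two $n$-state UFA.
\end{theorem}
\begin{proof}
The lower bounds are Theorems~\ref{thm:complement} and~\ref{thm:union}.
The upper bound for the complement is Theorem~\ref{thm:IK}.
The union $L_1\cup L_2$ is the disjoint union of $L_1$ and $\overline{L_1}\cap L_2$.
The direct product of two UFA is a UFA, and so is the union of two UFA for disjoint languages.
This gives $n+n\sqrt{n+1}\cdot 2^{n/2}$ states.
\end{proof}

The same witness shows exactly how weak the rank method can be.

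\begin{oldtheorem}[Schmidt~\cite{Schmidt}, see also Leung~\cite{Leung}]\label{thm:Schmidt}
The rank of the communication matrix of a language, over the rationals,
does not exceed the number of states in any UFA for this language.
\end{oldtheorem}

\begin{corollary}
Among the languages whose communication matrices have rank at most $r$,
the greatest size of a minimal UFA is $2^{\Theta(r)}$.
\end{corollary}
\begin{proof}
A $0/1$ matrix of rank $r$ has at most $2^r$ distinct rows,
since a row is determined by its entries in $r$ columns that span all the others.
So the language has a deterministic automaton with at most $2^r$ states.
Conversely, take the language from Theorem~\ref{thm:complement} for $n=r-1$.
By Theorem~\ref{thm:Schmidt}, its matrix has rank at most $r-1$.
The matrix of its complement is obtained by subtracting it from the all-ones matrix,
and so has rank at most $r$.
\end{proof}

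\section{Small alphabets}

The alphabet of $\mathcal A_h$ is exponential,
because a single symbol may move all cells of a layer to new positions.
In this section, they are moved one vertex at a time.

Fix a graph, a set $D$ of at most $c$ vertices,
and a set $\Lambda$ of at most $c^2$ pairs of vertices, all with first components in $D$.
The \emph{local relation} given by $(D,\Lambda)$ is obtained
by taking the pairs in $\Lambda$ and the pairs $(v,v)$ with $v\notin D$,
and keeping only those that are compatible with every pair in $\Lambda$.
This relation is coherent, since any two identity pairs are compatible.

Let $\rho$ be a coherent relation from an induced subgraph $G$ to another induced subgraph.
Assume that it is the identity outside of at most $c$ vertices of $G$,
and relates these vertices to at most $c$ vertices in total.
Then $\rho$ is the restriction of a local relation to the sources in $G$:
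it is enough to take these vertices as $D$ and their pairs as $\Lambda$.

The graph $U_h$ is extended to a graph $U'_h$ that has room for rearranging the vertices.
There are $3c$ \emph{registers} and three \emph{zones}, numbered modulo $3$.
A vertex of $U'_h$ consists of a \emph{place} and a \emph{mask}.
The place is either a register, or a zone together with a vertex of $U_h$.
The mask is a set of registers.
Adjacency is defined as follows.
\begin{itemize}
\item Within a zone, it is the adjacency in $U_h$.
\item A vertex $u$ in zone $i+1$ is adjacent to a vertex in zone $i$ if $\beta(u)=1$.
\item A vertex in a register is adjacent to a vertex in a zone if this register is in the mask of the latter.
\item Two vertices in distinct registers are adjacent if each register is in the mask of the other vertex.
\end{itemize}
This graph has $O(h)$ vertices.
Let $\mathcal A'_h$ be defined like $\mathcal A_h$,
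but on the graph $U'_h$, and with the local relations as the only symbols.
It is a UFA with $O(h)$ states and $h^{O(1)}$ symbols.

\begin{lemma}\label{lem:local}
Lemma~\ref{lem:express} holds for $\mathcal A'_{2d+1}$ in place of $\mathcal A_{2d+1}$.
\end{lemma}
\begin{proof}
Embed each layer $G_t$ into zone $t$ modulo $3$, by Lemma~\ref{lem:embedding}, with empty masks.
It is sufficient to obtain each symbol used in Lemma~\ref{lem:express},
on the vertices that can be reached before it, as a product of local relations.
This is clear for $v_0$ and $v_{m+1}$.
An element of $\Gamma_t$ is a product of elements with one non-trivial component,
and each of those moves at most $c$ vertices.

Consider a relation $\rho_t$.
By the construction of gates,
it is a relation between two sets $Y\subseteq V(G_{t-1})$ and $Y'\subseteq V(G_t)$, of at most $c$ vertices each,
extended by the identity on the waiting vertices of all enclosing calls.
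These \emph{common} vertices induce the same graph in both layers.

A \emph{move} changes the image of one vertex, so that the map remains an embedding.
Every move is performed by a local relation.
Any vertex $v$ can be brought to a vacant register.
For this, first change the other masks, one by one,
so that exactly the neighbours of $v$ list this register;
this does not affect adjacency while the register is vacant.
Then move $v$.
Whenever a vertex is put in a new place, its mask is set to the registers of its neighbours.
In particular, a vertex can be moved to a place in a zone,
provided that this gives it the correct adjacency to the other vertices in the zones.
The relation $\rho_t$ is now performed in four stages.
\begin{enumerate}
\item Bring the vertices of $Y$ to registers.
\item Choose vacant registers for $Y'$, and prepare the masks of the common vertices for them.
Then apply $\rho_t$ as a single local relation.
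The result is an embedding of $G_t$, with the common vertices still in the old zone.
\item Transfer the common vertices to their places in the new zone,
following the cells of $G_t$ from top to bottom.
The vertices of an unmarked cell are moved directly.
Those of a marked cell are first brought to registers.
They are moved to the new zone only once the next marked cell has left the old zone,
or the old zone has become empty.
\item Move the vertices of $Y'$ to their places, and clear all masks.
\end{enumerate}
At most $3c$ registers are occupied at any time.
Adjacency within each zone is correct, since each zone holds a part of an embedding.
In the third stage, if $u$ is in the new zone and $v$ is in the old one,
then the cell of $u$ is above the cell of $v$,
and either it is unmarked, or there is a marked cell strictly between them.
So their adjacency in $G_t$ is given by $\beta(u)$, as it is in $U'_h$.
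To keep this true within a cell,
each unmarked cell is also passed through vacant registers:
all its vertices leave the old zone before any of them enters the new one.
This uses no extra registers, because at that time only $Y'$ and at most one marked cell are held in them.
\end{proof}

\begin{theorem}\label{thm:small}
The lower bounds $2^{\Omega(n)}$ for complementation and union hold over alphabets of size $n^{O(1)}$.
Over a two-symbol alphabet, complementation requires $2^{\Omega(n/\log n)}$ states,
and so does union over a three-symbol alphabet.
\end{theorem}
\begin{proof}
The proofs of Theorems~\ref{thm:complement} and~\ref{thm:union}
use only Lemma~\ref{lem:express} and the size of the witness UFA.
So the first statement follows from Lemma~\ref{lem:local}.

For the second statement, each pair $(D,\Lambda)$ is encoded by a binary block of a fixed length $O(\log h)$.
The block names the vertices of $D$, then the first components of the pairs in $\Lambda$,
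and then their second components.
The name of a vertex consists of a constant number of bits
and of its position and reach in binary notation.
Whether two vertices are equal, adjacent or neither
is determined by the constant parts of their names and by comparisons between these numbers.

The new automaton stores a vertex of $U'_h$, its location within the current block,
and a constant number of bits.
Beginning a block at a vertex $v$, it compares $v$ with all names in the first two parts.
Then it guesses a vertex $v'$, remembers whether $v'=v$, replaces $v$ with $v'$,
and compares $v'$ with the remaining names.
At the end of the block it knows whether $(v,v')$ belongs to the local relation.
If so, it clears its extra bits, and otherwise it rejects.
The only initial and accepting state is $q_0$ at a block boundary.

A block need not be a valid code.
If its constant parts are malformed, the automaton rejects.
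Names with inadmissible numbers are treated as vertices of a larger graph with the same rules of adjacency.
The pairs listed in a block are treated in the same way whether or not their first components are in $D$,
and a vertex named as a first component is always regarded as belonging to $D$.
In every case, the block defines a coherent relation on $U'_h$,
and each pair in this relation is realized by exactly one path.
By Lemma~\ref{lem:unambiguous}, the automaton is a UFA.
It has $O(h\log h)$ states, and Lemma~\ref{lem:local} holds for it, with all strings encoded.
For $h=2d+1$, the lower bound $5^{d/2}$ is therefore $2^{\Omega(n/\log n)}$.
The union uses $\#$ as the third symbol.
\end{proof}

\section{Conclusion}

Complementation and union of UFA have state complexity $2^{\Theta(n)}$,
and therefore the known constructions cannot be improved beyond the constant in the exponent.
Table~\ref{tab:bounds} compares the new bounds with the earlier ones.

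\begin{table}[h]
\caption{The number of states in a UFA for the complement and for the union of $n$-state UFA.}
\label{tab:bounds}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
Alphabet & Lower bound~\cite{GoosKieferYuan} & \textbf{New lower bound} & Upper bound~\cite{IndzhevKiefer} \\
\hline
unrestricted & $n^{\widetilde\Omega(\log n)}$ & $2^{\Omega(n)}$ & $2^{n/2+O(\log n)}$ \\
\hline
of size $n^{O(1)}$ & $n^{\widetilde\Omega(\log n)}$ & $2^{\Omega(n)}$ & $2^{n/2+O(\log n)}$ \\
\hline
fixed & $n^{\widetilde\Omega(\log n)}$ & $2^{\Omega(n/\log n)}$ & $2^{n/2+O(\log n)}$ \\
\hline
\end{tabular}
\end{center}
\end{table}

The constant $\epsilon$ in Theorem~\ref{thm:complement} is very small,
mostly because every conceivable cell is allowed in $U_h$, and no attempt was made to optimize it.
It would be interesting to know whether the constant $1/2$ in the upper bound is optimal,
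and whether the logarithmic loss for a fixed alphabet can be avoided.

The proof depends on the exact count of accepting computations,
since it cancels them against each other using negative weights.
For this reason, it gives no bound on the size of an arbitrary NFA for the complement.
On the other hand, Lemma~\ref{lem:cubes} makes no assumptions specific to complementation,
and may be useful for other problems on UFA where the rank falls short.

\end{document}
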